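\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{te}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{pr}[lm]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\mar}{\operatorname{mar}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Complete systems for ternary forms]{On the degrees of a complete system of covariants for ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The invariants, covariants and concomitants of any collection of ternary forms of degree at most $d$ are shown to be generated in degree $d^{2+o(1)}$. The exponent $2$ is optimal, and the same upper bound holds for every semisimple group of rank two.
\end{abstract}

\maketitle

\section{Introduction}

Let $T_d$ be the space of complex ternary forms of degree $d$, on which $SL_3$ acts by substitution. The algebras
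$$
\C[T_d]^{SL_3},\qquad \C[T_d\oplus\C^3]^{SL_3},\qquad \C[T_d\oplus\C^3\oplus\C^{3*}]^{SL_3}
$$
consist of the invariants, the covariants and the concomitants of the form. A minimal set of homogeneous generators of such an algebra is a \emph{complete system}. For a reductive group $G$ and a $G$-module $M$, let $\beta(M)$ be the largest degree in a complete system of $\C[M]^G$.

Complete systems are known in few cases. For a binary form Gordan proved finiteness and treated the degrees $5$ and $6$, see \cite{GY}. The $147$ covariants of the septic are found in \cite{Bed}, and the degrees $9$ and $10$ in \cite{LO}. For an arbitrary degree $d$ one asks instead how far such a computation has to go. Jordan \cite{Jor} gave the bound $d^6$ for binary forms.

For ternary forms finiteness is due to Hilbert. Popov made the method of \cite{Hil} effective, with a bound of factorial growth; see the survey \cite{DK}. Derksen \cite{Der} found a polynomial bound for all reductive groups. It gives $\beta(T_d)=O(d^{18})$, the best published estimate we know of. For a torus of rank $r$ with weights of length at most $d$, the right order of magnitude is $d^r$, see \cite{PT}.

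The purpose of this paper is to find the exponent for ternary forms. We prove that, for $d\ge3$ and every $\varepsilon>0$,
$$
(d-1)^2\le\beta(T_d)\le C_\varepsilon d^{2+\varepsilon}.
$$
The upper bound holds for every module with highest weights of length $O(d)$ over a semisimple group of rank two, whatever its dimension. The constant comes from a compactness argument and is not explicit. We do not settle rank three and higher: Sections 2--4 are valid in every rank, but Section 5 is not.

The proof follows the plan of Gordan and Jordan, which is to replace the given forms by covariants of smaller order. Section 3 shows that about $\epsilon^{-r}$ forms suffice to multiply the order by $\epsilon$. Sections 4 and 5 show that the forms left over in this process can be disposed of. The binary case is proved on the way, as the first step of an induction. The lower bound is in the Appendix.

Several ideas are borrowed. Combining the Steinitz lemma \cite{GS} with the pigeonhole principle is the usual method for tori \cite{PT}. Lemma \ref{factor} adapts the proof of Stroh's theorem on perpetuants \cite{KP}. Lemma \ref{gordan} is a version of Gordan's lemma on transvectants of products \cite{GY}, expressed through the filtration by highest weights \cite{Pop}. Our extremal problems are modelled on those of Kempf and Ness \cite{KN} and on weighted Fekete points.

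\section{Preliminaries}

Let $G$ be a simply connected semisimple group of rank $r$ and $K$ a maximal compact subgroup. Fix a Weyl-invariant Euclidean norm on the weights. We write $\lambda\le\mu$ if $\mu-\lambda$ is a nonnegative real combination of simple roots, and $\rho$ for the half-sum of the positive roots. The irreducible module $V_\lambda$ has \emph{order} $\lambda$ and \emph{size} $|\lambda|$.

\subsection*{Multilinear invariants}
Let $I$ be a finite set of \emph{letters}, each carrying an irreducible module $V_i$, and put $V_S=\bigotimes_{i\in S}V_i$. Let $\phi$ be a nonzero invariant linear function on $V_I$. A set $S\subset I$ \emph{has order} $\mu$, and size $|\mu|$, if $\phi$ is nonzero on the $\mu$-isotypic part of $V_S$ tensored with $V_{I\setminus S}$. A set may have several orders. Its complement has the dual ones.

A family of sets is \emph{laminar} if any two members are nested or disjoint. The isotypic projections of such a family commute, and orders are attained \emph{jointly} if $\phi$ is nonzero on the common component. To retain orders already chosen, we apply the lemmas below to the corresponding projection of $\phi$. If disjoint sets $S,S'$ and their union jointly have orders $\mu,\mu',\lambda$, then
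$$
\lambda\le\mu+\mu',\qquad|\lambda-\mu|\le|\mu'|.
$$
To \emph{merge} a set $S$ of order $\mu$ is to restrict $\phi$ to a copy of $V_\mu$ in $V_S$ and to regard this copy as one letter. We choose the copy so that the retained orders are still attained.

Call $\phi$ \emph{primitive} if no proper nonempty set has order $0$. Merging preserves primitivity. Let $b_G(d)$ be the largest number of letters in a primitive $\phi$ whose letters have size at most $d$; for the trivial group it is $1$. For more than $b_G(d)$ such letters, $V_I^G$ is spanned by the spaces $V_S^G\otimes V_{I\setminus S}^G$ with $\emptyset\ne S\ne I$. Hence
\begin{equation}\label{beta}
\beta(M)\le b_G(d)\quad\text{if all constituents of $M$ have size at most $d$.}
\end{equation}

Conversely, a primitive $\phi$ gives $|I|\le\beta(\bigoplus V_i^*)$. By Weyl's polarization theorem \cite{Weyl}, to bound $\beta(M)$ one may assume that each irreducible module occurs at most as often as its dimension. Then $\dim M=d^{O(1)}$. Derksen's theorem \cite{Der} gives $\beta(M)\le\max(2,\frac38\sigma^2\dim M)$ with $\sigma=O(d^{\dim G})$. So there is a constant $C_0$ with
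\begin{equation}\label{apriori}
b_G(d)\le d^{C_0}\qquad(d\ge2).
\end{equation}

\subsection*{Extremal vectors}
Give each module a $K$-invariant Hermitian norm. A unit vector $u\in V_\lambda$ is \emph{extremal} if it is a highest weight vector for some Borel subalgebra $\mathfrak b$. By the Iwasawa decomposition,
$$
\log\|gu\|=\sigma(g,\lambda,\mathfrak b)
$$
for a smooth function $\sigma$ which is linear in $\lambda$. For $\xi\in i\mathfrak k$ with $|\xi|\le1$ we have $\log\|e^\xi u\|=\la J(u),\xi\ra+O(|\lambda||\xi|^2)$, where $|J(u)|=|\lambda|$.

If $u=\bigotimes u_i$ and $\phi(u)\ne0$, put
$$
F_S(g)=\phi(gu_S\otimes u_{I\setminus S})/\phi(u).
$$
If $F_S$ involves matrix coefficients of $V_\mu$, then $S$ has order $\mu$.

\begin{lm}\label{growth}
Let $F$ be a sum of matrix coefficients of modules of size at most $\Delta$. Suppose that $F(1)=1$, and that $|F(ke^\xi)|\le e^A$ for all $k\in K$ and all $\xi\in i\mathfrak k$ with $|\xi|\le t$. Then $F$ involves some $V_\mu$ with $t|\mu|\le A+C\log(2+\Delta)$.
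\end{lm}

\begin{proof}
Write $F=\sum\operatorname{tr}(a_\mu\pi_\mu)$. With Hilbert--Schmidt norms, the mean of $|F(ke^\xi k')|^2$ over $K\times K$ is $\sum\|a_\mu\|^2\|\pi_\mu(e^\xi)\|^2/(\dim V_\mu)^2$. Taking $\xi$ in the direction of $\mu$ gives $\|a_\mu\|\le e^{A-t|\mu|}\dim V_\mu$. Now use $\sum\operatorname{tr}a_\mu=1$.
\end{proof}

In the next two lemmas $d$ is large, there are at most $d^{O(1)}$ letters, and $\hat d$ stands for a quantity of the form $d(\log d)^{O(1)}$. We use the Steinitz lemma \cite{GS}: vectors of norm at most $1$ in $\mathbb R^k$ with sum zero can be ordered so that all partial sums have norm at most $k$.

\begin{lm}\label{row}
Let $X$ be a set of $n$ letters of size at most $d$, and let $X$ have order $\mu$. Let $y_i$, $i\in X$, be vectors of norm at most $d$ in a space of fixed dimension, with sum zero. Then $X$ can be arranged in a row with the following properties. The partial sums of the $y_i$ have norm at most $\hat d$. The members $Z$ of any laminar family of intervals have, jointly with $\mu$, orders $\le\frac{|Z|}n\mu+\hat d\rho$.
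\end{lm}

\begin{proof}
First let $X=I$, so that $\mu=0$. Consider a set $S$ of $k\ge2$ letters which has order $\lambda$. Merge its complement, and choose extremal vectors maximizing $|\phi(u)|$. As $\phi$ is invariant, $\prod\|gu_i\|\ge1$ for all $g$. So the $J(u_i)$ sum to zero, and their sum over $S$ has norm $|\lambda|$. By the Steinitz lemma, cut $S$ into halves so that the sums of the $J(u_i)$ and of the $y_i$ are halved up to $O(d)$. Let $G\times G$ act on the halves and apply Lemma \ref{growth} with $t=(kd)^{-1/2}$. By maximality we may take $A=t(|\lambda|/\sqrt2+Cd)+C$. Thus the halves jointly have sizes at most
$$
|\lambda|/\sqrt2+C(d+\sqrt{kd})\log d.
$$

Starting from $I$, this produces a binary tree of sets. A node with $k$ letters has $y$-sum $O(d)$ and size $O((d+\sqrt{kd})\log^2d)$. Retain the nodes with at most $d$ letters, merge the maximal ones among them, and repeat with the new letters. Each round but the last divides the number of letters by at least $d/3$. After $O(1)$ rounds we have a binary tree of depth $O(\log d)$ whose nodes have $y$-sums and joint sizes at most $\hat d$. Arrange the letters as its leaves, and take a tensor $v$ in the joint component with $\phi(v)\ne0$. Every interval is a disjoint union of $O(\log d)$ nodes, so on every interval $v$ has only components of size at most $\hat d$. It remains to decompose $v$ with respect to the given laminar family.

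In general, write $\mu$ as a sum of $O(1+|\mu|/d)$ dominant weights $\mu_j$ of length at most $d$. Merge the complement of $X$ into $V_\mu^*$ and pull $\phi$ back along $\bigotimes V_{\mu_j}^*\to V_\mu^*$. We call this \emph{splitting the complement}. Attach the vectors $(y_i,\mu/n)$ to the old letters and $(0,-\mu_j)$ to the new ones, and apply the first case. If an interval consists of $Z\subset X$ and a set $Z'$ of new letters, then $\sum_{Z'}\mu_j=\frac{|Z|}n\mu+O(\hat d)$. Every order of $v$ on $Z$ is $\le\sum_{Z'}\mu_j+\hat d\rho$, as required.
\end{proof}

\subsection*{Parabolic subgroups}
Let $\Pi$ be a nonempty set of simple roots, and let $LU$ be the standard parabolic subgroup whose Levi factor $L$ has the remaining simple roots. The \emph{central weight} $\bar\lambda$ is the class of $\lambda$ modulo the real span of the roots of $L$. Central weights inherit the partial order. The \emph{margin} of $\lambda$ is
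$$
\mar\lambda=\min_{\alpha\in\Pi}\la\lambda,\alpha^\vee\ra.
$$
The part of $V_\lambda$ of central weight $\bar\lambda$ is $V_\lambda^U$. The weight $\lambda-\sum c_\alpha\alpha$ has \emph{depth} $\sum_{\alpha\in\Pi}c_\alpha$.

Sending $v$ to the function $u\mapsto(\text{component of $uv$ in }V_\lambda^U)$ gives an embedding of graded $U$-modules
\begin{equation}\label{verma}
V_\lambda\hookrightarrow\C[U]\otimes V_\lambda^U,\quad\text{bijective in depth at most }\mar\lambda.
\end{equation}
This is dual to the standard presentation of $V_\lambda$ as a quotient of a parabolic Verma module. Hence, for any module $V'$, the projection
\begin{equation}\label{lift}
(V_\lambda\otimes V')^U\longrightarrow V_\lambda^U\otimes V'
\end{equation}
is injective. It is bijective if $\mar\lambda$ is at least a fixed constant times the largest size in $V'$. Its inverse, the \emph{lift}, is then $L$-equivariant and takes $y\otimes v$ into $V_\lambda\otimes\operatorname{span}(Uv)$.

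Injectivity has the following consequence. If a $U$-invariant tensor has only central weights $\le z$ on a set $S$ of letters, then it has only orders $\lambda$ with $\bar\lambda\le z$ on $S$.

\begin{lm}\label{factor}
For a suitable $\hat d$ the following holds. Let a set $X$ of letters of size at most $d$ have order $\mu$, and let $1\le N\le(\mar\mu)/\hat d$. Then $X$ can be partitioned into sets which have, jointly with $\mu$, orders $\nu_i$ such that
$$
\sum\bar\nu_i=\bar\mu,\qquad|\nu_i-c_i\mu|\le\hat d,\qquad\sum c_i=1,\qquad\frac1{3N}\le c_i\le\frac1N.
$$
\end{lm}

\begin{proof}
It suffices to split $X$ into two such sets with $c_1,c_2\in[\frac13,\frac23]$, and to repeat this for $O(\log d)$ generations.

Let $j=\lceil\log^2d\rceil$. Cut the row of Lemma \ref{row} into $j$ intervals, the first and the last having about $2/5$ of the letters each and the others sharing the rest evenly. Merge them into letters of orders $\lambda_1,\dots,\lambda_j$. Since $\mu\le\sum\lambda_i$, each $\lambda_i$ equals its share of $\mu$ up to $d(\log d)^{O(1)}$. So $\mu$ has depth $\Delta\le d(\log d)^{O(1)}$ in $\bigotimes V_{\lambda_i}$, and the hypothesis ensures that $\Delta\le\mar\lambda_i$ for all $i$.

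We claim that the $U$-invariants of depth $\Delta$ in $\C[U^j]$ are spanned by products of a $U$-invariant in the variables from a set $S$ and a $U$-invariant in the other variables, where $1\in S$ and $j\notin S$. By \eqref{verma}, the claim gives $S$ and its complement orders $\nu_1,\nu_2$ with $\bar\nu_1+\bar\nu_2=\bar\mu$. Each $\nu_i$ is at most the sum of its $\lambda$'s, and $\mu\le\nu_1+\nu_2$. The required estimates follow.

To prove the claim, multiply the Lie bracket of $U$ by a parameter. For nonzero values this gives an isomorphic graded group. The invariants are the polynomials in the $x_ix_j^{-1}$. The products in question span the polynomials in $x_ix_1^{-1}$, $i\in S$, and $x_ix_j^{-1}$, $i\notin S$. These generators vary continuously with the parameter, so it suffices to treat the abelian group $U=\C^k$.

Dually, we must show that a polynomial of degree at most $\Delta$ in $p_1,\dots,p_{j-1}\in\C^k$ is zero if it vanishes whenever $-p_1$ is a subset sum of $p_2,\dots,p_{j-1}$. Since $2^{\lfloor(j-2)/k\rfloor}>\Delta$, for one choice of $p_2,\dots,p_{j-1}$ these sums contain the grid $\{0,\dots,\Delta\}^k$. For that choice, hence for a generic one, they lie on no hypersurface of degree at most $\Delta$. This proves the claim.
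\end{proof}

\section{Covariants of small order}

The next statement takes the place of Jordan's lemma in the theory of binary forms.

\begin{pr}\label{small}
For every $\delta>0$ there is $n_0$ with the following property. Let $X$ be a set of $n\ge n_0$ letters of size at most $s$, where $s\ge n_0$, and let $X$ have size at most $ns/n_0$. Then, for some $\epsilon=2^{-j}$ with $1\le j\le n_0$, a nonempty subset of $X$ with at most $\epsilon^{-r-\delta}$ letters has size at most $\epsilon s$.
\end{pr}

\begin{proof}
Otherwise there is a sequence of counterexamples with $n_0\to\infty$. Splitting the complement of $X$, we may assume that all letters have size at most $s$ and that the proportion of letters outside $X$ tends to zero. Let $n$ now be the total number of letters. We shall find a subsequence and a constant $C$ such that, for each fixed small $\epsilon$, eventually some nonempty set of at most $C\epsilon^{-r}$ letters of $X$ has size at most $C\epsilon s$. This is a contradiction. Constants $C,c>0$ below are independent of $\epsilon$.

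\emph{An extremal problem.} Let $\Omega$ be the compact space of pairs $\omega=(\lambda,\mathfrak b)$, where $\lambda$ is real and dominant and $|\lambda|\le1$. The group $G$ acts on $\mathfrak b$. Choose finite-dimensional $K$-stable spaces of smooth functions whose sum is dense in $C(\Omega)$. Their evaluation maps, multiplied by rapidly decreasing constants, form a $K$-equivariant map $\iota$ of class $C^2$ from $\Omega$ to a real Hilbert space. The vector $\int\iota\,d\nu$ determines a probability measure $\nu$.

An extremal vector $u_i\in V_{\lambda_i}$ gives a point $\omega_i=(\lambda_i/s,\mathfrak b_i)$. Choose these points to maximize
$$
\log|\phi(u)|-\frac{sn}2|a|^2,\qquad a=\frac1n\sum\iota(\omega_i),
$$
and put
$$
f_\omega(g)=\sigma(g,\omega)+\la\iota(g\omega)-\iota(\omega),a\ra.
$$
Maximality gives, for every $S$ and every $g\in G$,
\begin{equation}\label{major}
\frac1s\log|F_S(g)|\le\sum_{i\in S}f_{\omega_i}(g)+\frac1{2n}\Bigl|\sum_{i\in S}\bigl(\iota(g\omega_i)-\iota(\omega_i)\bigr)\Bigr|^2.
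\end{equation}
Since $F_I=1$, the differentials of the $f_{\omega_i}$ at $1$ sum to zero.

Pass to a subsequence along which the empirical measures of the $\omega_i$ converge to a measure $\nu$. From now on define $f_\omega$ with $a=\int\iota\,d\nu$. Let $H\subset K$ be the stabilizer of $a$, which is also the stabilizer of $\nu$. For $h\in H$,
$$
f_\omega(hg)=f_\omega(g),\qquad f_{h\omega}(g)=f_\omega(h^{-1}gh).
$$
The function $\bar f=\int f_\omega\,d\nu$ has differential zero at $1$. The orbit map of $a$ embeds $K/H$, so for $k\in K$
\begin{equation}\label{decay}
\bar f(k)=-\tfrac12|ka-a|^2\le-c\dist(k,H)^2.
\end{equation}

\emph{Choice of the letters.} Let $T$ be a maximal torus of $H$, with Lie algebra $\mathfrak t$ of dimension $r'\le r$. Let $\Gamma\subset T$ be a finite subgroup with the same fixed vectors in $\mathfrak g$ as $T$, and put $f_\omega^\Gamma=\sum_{h\in\Gamma}f_{h\omega}$. The differential $p_\omega$ of $f^\Gamma_\omega$ at $1$ is a real linear function on $\mathfrak g$. It vanishes on $\mathfrak h$ and on the nonzero weight spaces of $T$.

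Cut the support of $\nu$ into small pieces, and use Carath\'eodory's theorem to match the mean of $p_\omega$ on each piece. This gives finitely many points $\theta_j$ of the support and weights $a_j>0$ of sum $1$ such that $\sum a_jp_{\theta_j}=0$ and $f^*=\sum a_jf^\Gamma_{\theta_j}$ is $C^2$-close to $|\Gamma|\bar f$ on $K$. Both functions vanish to second order along $H$. So $f^*$ also satisfies the inequality in \eqref{decay}.

The linear functions $\sum\lfloor\tau a_j\rfloor p_{\theta_j}$ are bounded uniformly in $\tau$. Let $\tau_0=C'$ if $r'=r$, and $\tau_0=C'/\epsilon$ if $r'<r$, with a large constant $C'$. Among the first $C\epsilon^{-r'}$ multiples of $\tau_0$, two give functions whose restrictions to $i\mathfrak t$ differ by at most $\epsilon$. Subtracting, we get positive integers $n_j=\tau a_j+O(1)$, with $\tau_0\le\tau\le C\epsilon^{-r}$, such that
$$
f=\sum n_jf^\Gamma_{\theta_j}=\tau f^*+E.
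$$
Here $E$ is bounded in $C^2$ independently of $\epsilon$ and $C'$. The differential $p=df(1)=dE(1)$ has norm at most $C\epsilon$ on $\mathfrak h_\C$.

For each $j$ and each $h\in\Gamma$ choose $n_j$ letters of $X$ whose points tend to $h\theta_j$, all these letters being distinct. This is possible because $h\theta_j$ lies in the support of $\nu$. They form a set $S$ of at most $C\epsilon^{-r}$ letters. By \eqref{major}, $\log|F_S|\le s(f+o(1))$ uniformly on compact sets.

\emph{A multiplier.} Let $\mathfrak m$ be the complexified orthogonal complement of $\mathfrak h$ in $\mathfrak k$. The variety $H_\C\backslash G$ is smooth and affine. So there is a left $H$-invariant regular function $\ell$ on $G$, in a bounded subset of a fixed finite-dimensional space, such that $\ell(1)=0$ and $p+d\re\ell(1)$ vanishes on $\mathfrak m$. If $r'=r$, then $p$ already vanishes on $\mathfrak m$, and we take $\ell=0$. The function
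$$
\Psi=f+\re\ell+|\ell|^2/(2\epsilon)
$$
is left $H$-invariant. Its differential at $1$ vanishes on $\mathfrak k$ and has norm at most $C\epsilon$. On $K$, both $E+\re\ell$ and $|\ell|^2$ are $O(\dist(k,H)^2)$. Hence $\Psi(k)\le-\dist(k,H)^2$ if $C'$ is large. By Taylor's formula,
$$
\Psi(ke^\xi)\le-\dist(k,H)^2+C\epsilon|\xi|+C_\epsilon\bigl(\dist(k,H)|\xi|+|\xi|^2\bigr).
$$
For a small $t=t(\epsilon)>0$ this is at most $2C\epsilon t$ whenever $|\xi|\le t$.

Now put $F=F_S\cdot(1+\ell/\epsilon)^{\lfloor\epsilon s\rfloor}$. Since $\log|1+z|\le\re z+|z|^2/2$, we have $\log|F|\le s(\Psi+o(1))$. By Lemma \ref{growth}, for large $s$ the function $F$ involves a module of size at most $3C\epsilon s$. The second factor of $F$ involves only modules of size $O(\epsilon s)$. So $F_S$ involves a module of size $O(\epsilon s)$.
\end{proof}

\section{Reduction to a Levi subgroup}

Fix $\Pi$. A \emph{word} consists of a set $F$ of letters, called the \emph{frame}, further letters $1,\dots,m$, and jointly attained orders $\mu_0,\dots,\mu_m$ of the sets $I_i=F\cup\{1,\dots,i\}$. We require the orders $\nu_f$ of the frame letters to satisfy $\sum\bar\nu_f=\bar\mu_0$.

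The word is \emph{minimal} if there are no jointly attained orders $\mu_i'$ of the $I_i$ with $\bar\mu'_i\le\bar\mu_i$ for all $i$ and $\bar\mu'_i\ne\bar\mu_i$ for some $i$. It is \emph{closed} if the lowest central weights of the letters outside $I_m$ sum to $-\bar\mu_m$.

For $f\in F$ put $E_f=V_f^U$. For $1\le i\le m$ let $E_i$ be the part of $V_i$ of central weight $\bar\mu_i-\bar\mu_{i-1}$. For a letter $i$ outside $I_m$ let $E_i$ be the part of lowest central weight. Write $E_S=\bigotimes_{i\in S}E_i$, and let $z(S)$ be its central weight.

Call $S\subset I_m$ \emph{liftable} if, starting from $E_{S\cap F}$ and adjoining the other letters of $S$ in their order, the margin condition for \eqref{lift} holds at every step. The successive lifts then give an $L$-map $\Lambda:E_S\to V_S^U$.

\begin{lm}\label{gordan}
Let the word be minimal.
\begin{enumerate}
\item[(i)] If $S$ and $I_m\setminus S$ are liftable, then $S$ has an order $\lambda$ with $\bar\lambda=z(S)$.
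\item[(ii)] If the word is closed and $\phi$ is primitive, then there is a nonzero $L$-invariant linear function $\psi$ on $E_I$ with the following property. It vanishes on $E_S^L\otimes E_{I\setminus S}$ whenever $\emptyset\ne S\ne I$ and both $I_m\cap S$ and $I_m\setminus S$ are liftable.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\mathcal F$ be the space of $U$-invariants in $V_{I_m}$, of central weight $\bar\mu_m$, which have only central weights $\le\bar\mu_i$ on each $I_i$. The \emph{leading term} of such a tensor is its component in $E_{I_m}$. Say that $\phi$ kills $y$ if it vanishes on $y\otimes V_{I\setminus I_m}$. The space $\mathcal F$ contains the highest weight vectors with joint orders $\mu_i$, so $\phi$ does not kill all of it.

Decompose $y\in\mathcal F$ according to the central weights of its orders on the $I_i$. Only sequences $\le(\bar\mu_i)$ occur. The components with a smaller sequence have leading term zero, and $\phi$ kills them by minimality. The remaining component is determined by its leading term, by repeated use of the injectivity of \eqref{lift}. So $\phi$ kills $y$ if its leading term is zero.

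In the situation of (i), the tensor $\Lambda x\otimes\Lambda x'$ lies in $\mathcal F$ for $x\in E_S$ and $x'\in E_{I_m\setminus S}$. Indeed, each lift only adds terms in which the preceding letters are lowered. Its leading term is $x\otimes x'$, and these span $E_{I_m}$. So $\phi$ does not kill all such tensors. Since $\Lambda x$ is $U$-invariant of central weight $z(S)$, this proves (i).

For (ii), consider the $G$-invariants in $V_I$ which have only central weights $\le\bar\mu_i$ on each $I_i$. Their leading terms lie in $E_I^L$. By the same argument, $\phi$ is nonzero on this space and depends only on the leading term. Extend the resulting function of the leading term to an $L$-invariant function $\psi$ on $E_I$.

Let $x\in E_S^L$. Applying $\Lambda$ to its factors in $I_m$, we obtain an $L$-map from the part of top central weight of $V^*_{S\setminus I_m}$ to $V_{S\cap I_m}^U$. It extends to a $G$-map which vanishes on the other constituents. This is an invariant $\tilde x\in V_S^G$ with leading term $x$. In the same way, $x'\in E^L_{I\setminus S}$ gives $\tilde x'$. The product $\tilde x\otimes\tilde x'$ lies in the space above, so
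$$
\psi(x\otimes x')=\phi(\tilde x\otimes\tilde x')=0.
$$
As $\psi$ is $L$-invariant, this proves (ii).
\end{proof}

\section{Balancing in rank at most two}

From now on $r\le2$. If $r=2$, we assume that $b_{SL_2}(d)\le d^{1+o(1)}$ has already been proved.

Let $\kappa>0$ be small and put $q=d^\kappa$. We write $A\lessapprox B$ if $A\le q^CB$ for all large $d$, where $C$ depends only on $G$. The threshold for $d$ may depend on all other parameters.

\begin{pr}\label{balance}
There is $C_1=C_1(G)$ such that the following holds for every $\delta>0$, all sufficiently small $\kappa$, and all large $d$. Let $\phi$ be primitive, with letters of size at most $d$. Let $X$ be a set of $n\ge d^{r+\delta}$ letters of size at most $s$, where $d^{1/2}\le s\le d$. Suppose that $X$ has size at most $R$, where $q^{C_1}s\le R\le ns$. Then some subset of $X$ with at least $n/2$ letters has size at most $R/\sqrt q$.
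\end{pr}

The proof takes the rest of the section. Suppose that the conclusion fails. The exponent $C_1$ is taken larger than the other exponents of $q$ which occur.

If $R<d$, merge the complement of $X$ into one letter. Otherwise use Lemma \ref{row} to merge it into at most $\lceil R/d\rceil$ letters of size at most $qd/2$. Now \emph{every} order of $X$ has length at most $qR$. Put
$$
t=R/q,\qquad e=ns/R\ge1,\qquad D=q^3s.
$$
Let $Y\subset X$ have at most $3n/4$ letters and size $O(t)$. Then $X\setminus Y$ has size at most $2qR$. By Lemma \ref{row} it can be arranged in a row in which
\begin{equation}\label{nat}
\text{intervals of $l$ letters have size at most }q^2s(1+l/e).
\end{equation}

\subsection*{A convex function}
Put $\eta=\kappa/(7C_0)$, so that $q^{1/\eta}\ge n^7$ by \eqref{apriori}. Let $\Theta_0$ be the Legendre transform of the function
$$
\xi\longmapsto\frac1{1+\eta}\sum_{\gamma>0}|\la\xi,\gamma\ra|^{1+\eta}
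$$
on the real weight space, the sum being over the positive roots. Put $\Theta(\lambda)=n\Theta_0(\lambda/t)$. This function is convex, Weyl-invariant, homogeneous, and positive away from $0$. In particular it is monotone for $\le$ on dominant weights. The displayed function is strongly convex on bounded sets, so $\nabla\Theta$ has Lipschitz constant $O(n/t^2)$ for $|\lambda|=O(t)$.

For a simple root $\alpha$, the number $\la\nabla\Theta(\lambda),\alpha\ra$ has the sign of $\la\lambda,\alpha\ra$, and
\begin{equation}\label{price}
|\la\nabla\Theta(\lambda),\alpha\ra|\asymp\frac nt\,\bigl|\la\lambda,\alpha\ra/t\bigr|^{1/\eta}.
\end{equation}
Indeed, $\xi=\nabla\Theta_0(\lambda)$ means that $\lambda=\sum_{\gamma>0}\operatorname{sgn}\la\xi,\gamma\ra\,|\la\xi,\gamma\ra|^\eta\gamma$. Take the product with $\alpha$, and pair each $\gamma\ne\alpha$ with its reflection in $\alpha$. Each pair contributes zero or a term with the sign of $\la\xi,\alpha\ra$, of magnitude $O(|\la\xi,\alpha\ra|^\eta)$. The term $\gamma=\alpha$ has exactly this magnitude.

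Choose $A\subset X$ and an order $\mu$ of $A$ to maximize $|A|-\Theta(\mu)$. Comparison with $A=\emptyset$ gives $|\mu|=O(t)$. So $|A|<n/2$, since the conclusion fails. By maximality,
\begin{equation}\label{max}
\Theta(\lambda)\ge\Theta(\mu)+|Z|\quad\text{for all $Z\subset X\setminus A$ and all orders $\lambda$ of $A\cup Z$.}
\end{equation}
This remains true after any merging, $|Z|$ always counting letters of $X$.

Apply \eqref{max} to an interval of $\lceil e\rceil$ letters from \eqref{nat}. It gives $e\le D|\nabla\Theta(\mu)|+O(nD^2/t^2)$. Since $R\ge q^{C_1}s$, we obtain
\begin{equation}\label{far}
|\nabla\Theta(\mu)|\gtrapprox n/t,\qquad|\mu|\gtrapprox R.
\end{equation}

For a dominant $\lambda\ne0$, let $\Pi(\lambda)$ be the set of simple roots $\alpha$ with $\la\lambda,\alpha^\vee\ra\ge|\lambda|/q$. It is nonempty. Call $\lambda$ \emph{regular} if $\Pi(\lambda)$ contains all simple roots.

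Our words will begin with an order $\mu_0$ of $A$ such that $|\mu_0|\asymp|\mu|$, and we take $\Pi=\Pi(\mu_0)$. The frame is obtained from $A$ by Lemma \ref{factor}, with $N=|\mu_0|/(q^3s)$, and merging. Its letters have size $\lessapprox s$, and
\begin{equation}\label{frame}
\sum\nu_f=\mu_0+O(|\mu_0|/q^2).
\end{equation}
It can be divided into two halves, in each of which the sum of the orders has margin at least $|\mu_0|/(4q)$.

\subsection*{Counting central weights}
Suppose that the letters $1,\dots,m$ of a minimal word are partitioned into $N\gtrapprox R/s$ \emph{units}. Suppose that there is $W\ge s$ with $qNW\le\mar\mu_0$ such that one of the following holds.
\begin{enumerate}
\item[(a)] The sizes of the letters in each unit sum to at most $W$. Then any subset of a unit is called a \emph{cut}.
\item[(b)] The group $L$ is a torus, the units are intervals, and the letters $1,\dots,m$ have size at most $W$. The cuts are the initial segments $S$ of the units, and $|z(S)|\le W$ for each of them.
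\end{enumerate}
Note that $W\lessapprox s$. For each unit count the distinct values of $z$ on its cuts, and let $\Sigma$ be the total over all units.

\begin{lm}\label{count}
In this situation $\Sigma\lessapprox d^r$.
\end{lm}

\begin{proof}
Let $S\subset I_m$ meet each unit in a cut or in the complement of a cut. Subtracting simple roots of $L$ does not decrease margins. So $S$ is liftable provided that
\begin{equation}\label{room}
\mar\sum_{f\in S\cap F}\nu_f\ \ge\ CW\cdot\#\{\text{units meeting }S\}.
\end{equation}

We have $\mar\mu_m\gtrapprox|\mu_m|$. Close the word by applying Lemma \ref{factor}, for the opposite parabolic subgroup, to $I\setminus I_m$ and merging. If the margin is too small for that lemma, merge $I\setminus I_m$ into one letter instead. Either way the new letters have size $\lessapprox d$, and the word is still minimal. Let $\psi$ be given by Lemma \ref{gordan}.

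Regard $\psi$ as a multilinear invariant of $L'=[L,L]$, with each unit as one letter, and restrict it to irreducible constituents. Attach to each letter the vector $(z,\frac ds w)$. Here $w=\nu_f$ for a frame letter, $w=-\frac1N\sum\nu_f$ for a unit, and $w=0$ otherwise. These vectors sum to zero and have norm $\lessapprox d$. Arrange the letters by Lemma \ref{row}, or by the Steinitz lemma if $L'$ is trivial. The partial sums of $z$ are then $\lessapprox d$, and those of $w$ are $\lessapprox s$.

To each cut of a unit assign its central weight plus the partial sum of $z$ preceding the unit. There are $\lessapprox d^{|\Pi|}$ possible values, so one value occurs in $\gtrapprox\Sigma/d^{|\Pi|}$ different units. Keep every $\lceil q^C\rceil$-th of these units, with $C$ large, and cut the row, read cyclically, at the corresponding cuts.

This divides $I$ into $\gtrapprox\Sigma/d^{|\Pi|}$ blocks of central weight zero. They jointly have $L'$-sizes $\lessapprox d$. A block contains $j\ge q^C-1$ whole units, and the orders of its frame letters sum to $\frac jN\sum\nu_f$ up to an error $\lessapprox s$. This sum has margin at least $jqW/3$. So every union of blocks satisfies \eqref{room}.

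By Lemma \ref{gordan}, merging the blocks gives a primitive invariant of $L'$. The group $L'$ is trivial or $SL_2$, so there are $\lessapprox d^{r-|\Pi|}$ blocks.
\end{proof}

It now suffices to construct such a word with $\Sigma\gtrapprox n$, because for small $\kappa$ this contradicts $n\ge d^{r+\delta}$.

\subsection*{The case $r=2$, $e<qD$}
Put $p=\lfloor|\mu|/(q^5D)\rfloor$. Then $p\gtrapprox R/s=n/e$. Since $n\ge d^{2+\delta}$, we have $p\ge e$, and $e^2/n\le d^{-\delta/2}$.

From the row \eqref{nat} for $Y=A$, take $p$ consecutive intervals of length $1$, then $p$ of length $2$, and so on through the powers of two $l\le e$. Merge them into letters $1,\dots,m$ of size at most $D$, which we call \emph{pieces}. Their sizes sum to at most $|\mu|/q^4$. Let $i(l)$ be the last piece of length $l$.

There is a tensor $v$ with $\phi(v)\ne0$ which has order $\mu$ on $A$ and size $\lessapprox spl/e$ on each set $\{1,\dots,i(l)\}$. Decomposing $v$, we obtain joint orders $\mu_i$ of the sets $A\cup\{1,\dots,i\}$ such that
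$$
\mu_0=\mu,\qquad\Theta(\mu_{i(l)})-\Theta(\mu)\lessapprox pl,\qquad\Theta(\mu_i)=O(n).
$$
Replace them by joint orders minimizing $\sum a_i(\Theta(\mu_i)-\Theta(\mu))$, where $a_0=n$, $a_{i(l)}=1/(pl)$, and $a_i=n^{-2}$ otherwise. All terms are nonnegative by \eqref{max}, and the minimum is $\lessapprox1$. So now
\begin{equation}\label{excess}
0\le\Theta(\mu_0)-\Theta(\mu)=o(1),\qquad\Theta(\mu_{i(l)})-\Theta(\mu_0)\lessapprox pl.
\end{equation}
By homogeneity, $|\mu_0|\asymp|\mu|$ and \eqref{far} holds for $\mu_0$. Form the frame, retaining these orders.

Let $\lambda$ be an order of the union of $A$ with some pieces. Let $\lambda'$ be a weight with $|\lambda'-\mu_0|\le|\mu_0|/q^2$. We claim that
\begin{equation}\label{flat}
\begin{aligned}
\bar\lambda=\bar\lambda'\quad&\Longrightarrow\quad\Theta(\lambda)\le\Theta(\lambda')+n^{-5},\\
\bar\lambda<\bar\lambda'\quad&\Longrightarrow\quad\Theta(\lambda)<\Theta(\lambda'),
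\end{aligned}
\end{equation}
and that the word is minimal. For regular $\mu_0$ both claims follow from \eqref{price}.

Otherwise let $\Pi=\{\alpha\}$, and let $\alpha'$ be the other simple root. By \eqref{frame}, $\lambda\le\mu_0+O(|\mu_0|/q^2)\rho$. So $\bar\lambda\le\bar\lambda'$ implies
$$
\lambda\le\lambda'+(|\mu_0|/q)\alpha'-c\alpha,
$$
where $c$ is a positive constant if $\bar\lambda<\bar\lambda'$, and $c=0$ otherwise. The right side is dominant. By \eqref{price}, the shift along $\alpha'$ changes $\Theta$ by $O(nq^{-1/\eta})$, which is less than $n^{-5}$. If $c>0$, the shift along $\alpha$ lowers $\Theta$ by an amount $\gtrapprox n/t$, hence by at least $2/n$. This proves \eqref{flat}. It also shows that a sequence violating minimality would lower the weighted sum by at least $n^{-3}-O(n^{-4})>0$. So the word is minimal.

Put $h_i=\la\nabla\Theta(\mu_0),\mu_i-\mu_{i-1}\ra$. Apply Lemma \ref{gordan}(i) to the piece $i$ together with half of the frame, and then add the other half. We find that $A\cup\{i\}$ has an order $\lambda$ with $\bar\lambda\le\bar\mu_0+\bar\mu_i-\bar\mu_{i-1}$. If the piece has length $l$, then \eqref{max}, \eqref{excess} and \eqref{flat} give
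$$
l\le h_i+O(nD^2/t^2)+o(1).
$$
Here $nD^2/t^2\lessapprox e^2/n$, so $h_i\ge l/2$. On the other hand, convexity and \eqref{excess} give $\sum_{i\le i(l)}h_i\lessapprox pl$. So there is a positive integer $Q\lessapprox1$ such that, for each $l$, at least half of the pieces of length $l$ have $h_i\le Ql$.

Form $N=\lfloor p/(8Q)\rfloor$ units, each containing $4Q$ such pieces of every length, and distribute the other pieces evenly among them. We are in situation (a). In each unit, the $h_i$ of the $4Q$ chosen pieces of length $l$ sum to at least $2Ql$, which bounds each chosen $h_i$ of length $2l$. By induction on $l$, the subset sums of the chosen $h_i$ have gaps at most $Q$, and they reach $Qe$. Thus at least $e/2$ of these sums differ pairwise by at least $1$. By \eqref{price}, two cuts with the same central weight have sums differing by $o(1)$. Hence $\Sigma\ge Ne/2\gtrapprox n$.

\subsection*{Bisection}
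For the remaining cases we need rows on which one coordinate is controlled exactly. Let $\alpha\in\Pi(\mu)$. Let $x(\lambda)$ be the coefficient of $\alpha$ in $\lambda$, scaled so as to be integral on weights. Let $Y\subset X$ have at most $3n/4$ letters and an order $\lambda$ with $|\lambda-\mu|\le|\mu|/q^2$.

Suppose that a set $Z\subset X\setminus Y$ with at least two letters has size at most $D$, and that $Y\cup Z$ has order $\lambda'$, all jointly. By Lemma \ref{row}, cut $Z$ into halves $Z',Z''$ of size at most $D$. Merge them and drop the condition on $Z$. We claim that, after interchanging the halves if necessary, $Y\cup Z'$ has jointly with $\lambda,\lambda'$ an order $\lambda''$ such that
\begin{equation}\label{half}
x(\lambda'')\le\tfrac12\bigl(x(\lambda)+x(\lambda')\bigr).
\end{equation}
Indeed, use \eqref{lift} for the parabolic subgroup defined by $\{\alpha\}$. The projected $\phi$ does not kill the lift of some $y\otimes v'\otimes v''$, where $v',v''$ have weights $w',w''$ with $x(w'+w'')=x(\lambda'-\lambda)$. On $Y\cup Z'$ all weights of this lift, hence all its orders, satisfy $x\le x(\lambda+w')$. Likewise on $Y\cup Z''$ they satisfy $x\le x(\lambda+w'')$. One of the two bounds gives \eqref{half}.

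Let $h_*\asymp D$ be the least power of two which exceeds $x$ on the ball of radius $D$. Let $h$ be a power of two with $1\le h\le h_*$, and assume that $h=h_*$ or $e\ge qD$. Start with $\lceil e\rceil$ letters from \eqref{nat}, and pass to the half $Z'$ a total of $\log_2(h_*/h)$ times. Then bisect what remains down to single letters, keeping both halves each time. We obtain a nonempty \emph{row of level $h$}. It has at least $he/(2h_*)$ letters, and the unions of $Y$ with its initial segments jointly have orders $\lambda_i$ such that
\begin{equation}\label{level}
x(\lambda_i-\lambda)<h,\qquad|\lambda_i-\lambda|\le qD.
\end{equation}
For $h=1$ the first inequality says that $x(\lambda_i)\le x(\lambda)$.

\subsection*{The case $r=2$, $e\ge qD$, $\mu$ not regular}
Let $\alpha'\notin\Pi(\mu)$, and take a row of level $1$ for $Y=A$. Then $\lambda_1\le\mu+CqD\alpha'$, and the right side is dominant. By \eqref{price}, $\Theta(\lambda_1)\le\Theta(\mu)+o(1)$. This contradicts \eqref{max}.

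\subsection*{The case of regular $\mu$, with $r=1$ or $e\ge qD$}
Take $\mu_0=\mu$ and form the frame. Now $L$ is a torus. The word with $m=0$ is minimal by \eqref{price} and \eqref{max}. We extend it by letters of $X\setminus A$, always staying within $|\mu|/q^2$ of $\mu$. In any minimal word of this kind,
\begin{equation}\label{noloop}
\mu_j\not\le\mu_i\qquad\text{for }i<j.
\end{equation}
Indeed, apply Lemma \ref{gordan}(i) to the letters $i+1,\dots,j$ and half of the frame. It shows that $A\cup\{i+1,\dots,j\}$ has an order $\le\mu+\mu_j-\mu_i$. By \eqref{max}, this order is not $\le\mu$.

Let $r=2$, and let $x,y$ be the scaled coefficients of the two simple roots. Put $D_1=q^2D$, $D_2=qD_1$ and $W=qD_2$. We build the word one unit at a time, and measure the \emph{position} $(x,y)$ from the beginning of the current unit.

For each level $h$, take a row of level $h$ with $Y$ the current word. Consider the jointly attained continuations of the word along initial segments of this row which lie termwise below the $\lambda_i$ and do one of the following:
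\begin{itemize}
\item end at a position with $x<-D_2$ (an \emph{exit});
\item are not exits, and lower $y$ by more than $D_1$ in total (a \emph{dip});
\item are neither, and use the whole row (a \emph{full move}).
\end{itemize}
Choose one of least length, and among those a termwise minimal one. This is the \emph{move of level $h$}. A termwise smaller continuation would again be of one of the three kinds, so the extended word is minimal. Since the length is least, neither threshold is crossed before the last letter. By \eqref{level}, a move raises $x$ by less than $h$ and $y$ by at most $D_1$. By \eqref{noloop}, a move of level $1$ never takes $y$ below its starting value.

If some move is an exit, or if the move of level $h_*$ is full, make this move and end the unit. Otherwise the move of level $1$ is full and that of level $h_*$ is a dip. We then proceed as follows.
\begin{itemize}
\item If the position has $y<0$, make the move of level $1$.
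\item If $y\ge0$, select $h$ such that the move of level $h$ is full and that of level $2h$ is a dip. On the odd-numbered occasions within the unit on which this $h$ is selected, make the full move. On the even-numbered ones make the dip.
\end{itemize}
End the unit also when a move brings it to at least $e$ letters. So a unit has at most $3e$ letters.

Throughout the unit, $y\ge-2D_1$ and $x\ge-2D_2$. For each $h$, the moves made under the second rule alternate, so their total contribution to $y$ over any period is at most $D_1$. Looking back to the last time when $y$ was negative, or to the start, we get $y\le D_1(\log_2h_*+3)\le D_2$. A full move of level $h$ has at least $he/(2h_*)$ letters, and every dip of level $2h$ follows its own full move of level $h$. Hence $x\le O(h_*)$. All positions in the unit therefore have norm at most $W$.

Interchange the two simple roots after each unit. Two consecutive units cannot both end in an exit, since together they would lower both coordinates, contrary to \eqref{noloop}. So of any two consecutive units, one has at least $e$ letters.

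If $r=1$, a unit is a single move of level $h_*$, with $x\le0$ as the exit condition and no dips. Exits are excluded by \eqref{noloop}. So each unit has $\lceil e\rceil$ letters, and its positions have norm at most $W=q^4D$.

In both cases build $N=\lfloor|\mu|/(q^3W)\rfloor\gtrapprox R/s$ units. They use at most $3eN\le n/4$ letters and stay within $|\mu|/q^3$ of $\mu$, so the construction can be completed. We are in situation (b). By \eqref{noloop}, distinct cuts of a unit have distinct weights. Hence $\Sigma\ge\lfloor N/2\rfloor e\gtrapprox n$.

All cases lead to a contradiction, and Proposition \ref{balance} is proved. \qed

\section{The degrees of a complete system}

We can now combine Propositions \ref{small} and \ref{balance}.

\begin{te}
Let $G$ be a connected semisimple complex group of rank $r\le2$, and let $\varepsilon>0$. There is a constant $C$ such that
$$
\beta(M)\le Cd^{r+\varepsilon}
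$$
for every $d\ge1$ and every $G$-module $M$ whose highest weights have length at most $d$.

In particular, the invariants, covariants and concomitants of any number of ternary forms of degree at most $d$ are generated in total degree $O(d^{2+\varepsilon})$. The exponent $2$ cannot be lowered, even for the invariants of one form.
\end{te}

\begin{proof}
We may assume that $G$ is simply connected, and we treat $r=1$ before $r=2$. Put
$$
\tau=\limsup_{d\to\infty}\frac{\log b_G(d)}{\log d},
$$
which is finite by \eqref{apriori}. By \eqref{beta} it suffices to show that $\tau\le r$. Suppose that $\tau>r+3\delta$, where $0<\delta<1$. Take a large $d$ with $n=b_G(d)\ge d^{r+3\delta}$, and a primitive $\phi$ with $n$ letters of size at most $d$.

Applying Proposition \ref{balance} $O(1/\kappa)$ times gives the following statement, valid also after merging into letters of size at most $d$. Here $c>0$ is independent of $d$.
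\begin{enumerate}
\item[($*$)] If $d^{1/2}\le s\le d$, then any set $X$ of at least $d^{r+2\delta}$ letters of size at most $s$ has a subset with at least $c|X|$ letters whose size is at most $q^{C_1}s$.
\end{enumerate}

Put $\gamma=\delta/(2(r+\delta))$ and $s_0=d^{1-\gamma}$. We merge letters repeatedly and give each letter a label $s=2^{-j}d$. A letter with label $s$ is to have size at most $s$ and to consist of at most $(d/s)^{r+\delta}$ original letters. Initially all labels are $d$.

Suppose that at least $d^{r+2\delta}$ letters have the same label $s\ge s_0$. By ($*$) and Proposition \ref{small}, we can merge at most $\epsilon^{-r-\delta}$ of them into a letter of size at most $\epsilon s$. Give it the label $\epsilon s$. Continue as long as possible.

At the end, the letters with labels at least $s_0$ account for $O(d^{r+5\delta/2}\log d)=o(n)$ original letters. Every other letter has label at least $2^{-n_0}s_0$, so it consists of $O(d^{\gamma(r+\delta)})$ original letters. Hence there are at least $c'nd^{-\gamma(r+\delta)}\ge d^{r+2\delta}$ letters of size at most $s_0$. Apply ($*$) to them, and merge the complement of the resulting subset into one letter. This gives a primitive invariant which shows that
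$$
b_G\bigl(d^{1-\gamma+C_1\kappa}\bigr)\ge c''d^{-\gamma(r+\delta)}\,b_G(d).
$$
Letting $d\to\infty$ along a sequence which realizes $\tau$, we get
$$
\tau(1-\gamma+C_1\kappa)\ge\tau-\gamma(r+\delta).
$$
As $\kappa\to0$ this gives $\tau\le r+\delta$, a contradiction.

For ternary forms take $G=SL_3$, and let $M$ be the sum of the spaces of forms, with $\C^3$ and $\C^{3*}$ added as needed. The last assertion is proved in the Appendix.
\end{proof}

\section{Appendix}

We show that $\beta(T_d)\ge(d-1)^2$ for $d\ge3$, by the usual restriction to a torus. The curve defined by
$$
f=x^d+xy^{d-1}+yz^{d-1}
$$
is smooth, so its discriminant is nonzero. Hence some member of any complete system of invariants does not vanish at $f$. It contains a monomial in the coefficients of $x^d$, $xy^{d-1}$ and $yz^{d-1}$, say with exponents $a,b,c$. Invariance under the diagonal torus gives
$$
ad+b=b(d-1)+c=c(d-1).
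$$
Thus $b=(d-2)k$, $c=(d-1)k$ and $ad=(d^2-3d+3)k$ for a positive integer $k$. So $d$ divides $3k$, and the degree of the invariant is
$$
a+b+c=\frac{3k}d(d-1)^2\ge(d-1)^2.
$$

\end{document}
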